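\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\D}{{\mathcal D}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\Hor}{{\mathcal H}}
\newcommand{\scri}{{\mathcal I}^+}
\newcommand{\eps}{\epsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Mirr}{M_{\rm irr}}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}\par\nobreak\smallskip}

\begin{document}

\title{Adiabatic extraction of energy from charged black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the scattering of charged scalar radiation by a black hole in the fully nonlinear, spherically symmetric Einstein--Maxwell--charged scalar field system, for an arbitrary nonzero coupling constant. We prove that radiation sent in from arbitrarily far away can turn a subextremal Reissner--Nordstr\"om black hole into a different one if and only if the second has larger horizon area. Consequently, the Christodoulou--Ruffini bound is sharp: every amount of energy smaller than $M-\Mirr$ is extracted from the black hole, and carried to null infinity, by some smooth solution. Near extremality this amount approaches half the mass. Our approach is to prescribe a slowly varying event horizon and to solve the field equations outwards. It rests on adiabatic estimates of high order and on a separation of the outgoing wave far from the black hole, and it does not require a stability theorem.
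\end{abstract}

\section{Introduction}

A charged or rotating black hole can serve as a source of energy. For example, a charged scalar wave of low frequency is reflected by a Reissner--Nordstr\"om black hole with increased amplitude, at the expense of the mass $M$ and the charge $Q$ of the hole \cite{Be1}. This effect, called superradiance, is the wave analogue of the Penrose process \cite{Pe}. By adding up the effects of test particles, Christodoulou and Ruffini \cite{Ch1,CR} found that the irreducible mass
\begin{equation*}
\Mirr(M,Q):=\tfrac12 r_+(M,Q),\qquad r_+(M,Q):=M+\sqrt{M^2-Q^2},
\end{equation*}
cannot decrease, and that it stays constant in a limiting class of {\it reversible transformations}. They concluded that the energy available for extraction is $M-\Mirr$. The upper bound is a consequence of Hawking's area theorem \cite{Ha}. The claim that the bound can be approached is an existence problem for the Einstein equations, in a regime where the black hole changes by a large amount.

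There is a well developed mathematical theory of superradiance on a {\it fixed} background (see \cite{Ba,FKSY,DRS,Ga}). In particular, Finster, Kamran, Smoller and Yau \cite{FKSY} proved that wave packets extract energy from a Kerr black hole, and computed the resulting infinitesimal changes of its parameters. Much less is known when backreaction is included. Bekenstein \cite{Be2} argued, on the basis of the linear theory, that charged scalar waves can be used to prepare any Reissner--Nordstr\"om black hole from one of smaller area. Nonlinear superradiance has been observed numerically \cite{ERP,BR}, with efficiencies $\Delta M/\Delta(M-\Mirr)$ of up to about $0.6$. Repeated Penrose processes can be far from reversible \cite{Ru}. The closest exact result is due to Nakao, Okawa and Maeda \cite{NOM}, who nearly attain the bound for an extremal black hole by means of two infinitely thin shells, with a transfer of charge at their collision that is prescribed by hand. We know of no earlier proof, for smooth solutions of a self-gravitating field theory, that scattering can lower the mass of a black hole at all.

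In this paper, we solve the existence problem for nonrotating, subextremal black holes coupled to a massless charged scalar field. We show that the area theorem is the {\it only} restriction on the final state (Theorem 2.2), and hence that $M-\Mirr$ is the supremum of the extractable energy (Corollary 2.3). Both results follow from an adiabatic theorem, Theorem 6.1, which associates exact solutions to quasi-static processes. These solutions arise from characteristic initial data. They begin as an exact Reissner--Nordstr\"om black hole, possess a future complete null infinity, and settle down to a black hole with exactly prescribed parameters.

Our approach is to prescribe on the event horizon a scalar field of amplitude $\sqrt\eps$ and duration $1/\eps$. The idea of designing the event horizon first, and of solving Raychaudhuri's equation backwards along it, is taken from the gluing construction of Kehle and Unger \cite{KU}; see \cite{DHR,GB} for other constructions from horizon data. The horizon alone does not tell us whether energy has been extracted. One must connect it to null infinity without altering the initial black hole, and this is the main part of our work. We solve the equations in a spatial direction, a familiar device in spherical symmetry (see, e.g., \cite{Da}). We thereby avoid the question of mode stability at large coupling, which is raised in \cite{Ga}.

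The difficulty is the Coulomb field. It is of critical strength at large distances, and the direct estimates lose a factor $r^K$, with $K$ large. We use that the radiation has nonzero frequency at infinity, which plays the role of a gap condition. It allows us to confine the loss to a time derivative of very high order, where it is compensated by powers of $\eps$.

\section{Transitions between charged black holes}

In this section, we introduce the model and state the main result. The Einstein--Maxwell--charged scalar field equations are
\begin{equation}\label{EM}
\begin{gathered}
R_{\mu\nu}=2\re(D_\mu\phi\overline{D_\nu\phi})+2F_{\mu\alpha}F_\nu{}^\alpha-\tfrac12 g_{\mu\nu}F_{\alpha\beta}F^{\alpha\beta},\\
\nabla^\mu F_{\mu\nu}=-e\im(\overline\phi D_\nu\phi),\qquad D^\mu D_\mu\phi=0,
\end{gathered}
\end{equation}
where $F=dA$, $D=\nabla-ieA$ and $e\neq0$. We set $e=1$.\footnote{This is no restriction, as one sees by replacing $(g,A)$ with $(e^2g,eA)$. We make no assumption on the size of the masses.} We consider spherically symmetric solutions in ingoing Bondi coordinates,
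\begin{equation}\label{metric}
g=2\Omega\,dv\,(dr-b\,dv)+r^2g_{S^2},\qquad A=\omega\,dv,\qquad \Omega>0.
\end{equation}
A prime denotes $\partial_r$. The {\it outgoing rays} are the integral curves of $L:=\partial_v+b\,\partial_r$, and $\D:=L-i\omega$ is the covariant derivative along them. The charge $Q$ and the renormalized Hawking mass $m$ are defined by
\begin{equation}\label{Qm}
\omega'=\frac{\Omega Q}{r^2},\qquad \frac{2b}{\Omega}=1-\frac{2m}{r}+\frac{Q^2}{r^2}.
\end{equation}
As we recall in the Appendix, (\ref{EM}) is equivalent to the equations
\begin{gather}
(\log\Omega)'=r|\phi'|^2,\qquad (2rb)'=\Omega\Big(1-\frac{Q^2}{r^2}\Big),\qquad Q'=r^2\im(\overline\phi\phi'),\label{hyp}\\
(\D+b')(r\phi)'=W\,r\phi,\qquad W:=\frac{b'}{r}+\frac{i\omega'}{2},\label{wave}
\end{gather}
together with the constraints
\begin{equation}\label{con}
LQ=-r^2\im(\overline\phi\,\D\phi),\qquad Lm=\frac{r^2}{\Omega}|\D\phi|^2+\frac Qr\,LQ .
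\end{equation}
The Reissner--Nordstr\"om solutions have $\phi=0$, $\Omega=1$ and constant $(m,Q)$.

Let $|Q_0|<M_0$ and $|Q_1|<M_1$. By a {\it transition} from $(M_0,Q_0)$ to $(M_1,Q_1)$ we mean a solution on a region
\begin{equation*}
\M=\{v\ge0,\ r_\Hor(v)\le r\le r_\Gamma(v)\}
\end{equation*}
between two outgoing rays $\Hor$ and $\Gamma$, which is smooth up to the boundary and has the following properties.
\begin{itemize}
\item[(A1)] {\it Initial state.} Near $v=0$ we have $\phi=0$, $\Omega=1$ and $(m,Q)=(M_0,Q_0)$. Moreover, $r_\Hor(0)\ge r_+(M_0,Q_0)$.
\item[(A2)] {\it Null infinity.} We have $b>0$ on $\M\setminus\Hor$. Along each outgoing ray other than $\Hor$, $r\to\infty$, and $m$ and $Q$ tend to finite limits, the Bondi mass and charge. The endpoints of these rays form $\scri$. The Bondi time $U$, with $U=0$ on $\Gamma$, is well defined and has range $[0,\infty)$.\footnote{If $u$ is any label of the outgoing rays with $u'<0$, then $dU/du=\lim_{v\to\infty}\Omega/(b|u'|)$. We put $U=\infty$ on $\Hor$.}
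\item[(A3)] {\it Final state.} Along $\Hor$, $r\to r_+(M_1,Q_1)$. Furthermore, $(m,Q,r\phi)\to(M_1,Q_1,0)$ uniformly on $\{v\ge t,\ U\ge t\}$, as $t\to\infty$.
\end{itemize}
Thus $\Hor$ is the event horizon, and $\M$ is the exterior part of the future development of characteristic data on $\{v=0\}\cup\Gamma$. All incoming radiation enters through $\Gamma$. If $M_\Gamma$ is the Bondi mass of $\Gamma$, then the energy sent in and the energy radiated to $\scri$ are
\begin{equation}\label{energies}
E_{\rm in}:=M_\Gamma-M_0,\qquad E_{\rm out}:=M_\Gamma-M_1 .
\end{equation}
The area theorem takes the following form.

\head{Proposition 2.1}
{\it If there is a transition from $(M_0,Q_0)$ to $(M_1,Q_1)\ne(M_0,Q_0)$, then $\Mirr(M_1,Q_1)>\Mirr(M_0,Q_0)$.}

\medskip
{\it Proof.} Since $b\ge0$, the function $r_\Hor$ is nondecreasing. By (A1) and (A3), $r_+(M_1,Q_1)\ge r_+(M_0,Q_0)$. In the case of equality, $r$ is constant and $b=0$ on $\Hor$. Then $m=r/2+Q^2/2r$ there, so that $Lm=QLQ/r$. Now (\ref{con}) gives $\D\phi=0$, and hence $LQ=Lm=0$ on $\Hor$. $\Box$

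\medskip
Our main result is the converse.

\head{Theorem 2.2 (Accessible final states)}
{\it Let $(M_0,Q_0)\neq(M_1,Q_1)$, with $|Q_0|<M_0$ and $|Q_1|<M_1$. There is a transition from $(M_0,Q_0)$ to $(M_1,Q_1)$ if and only if
\begin{equation}\label{area}
\Mirr(M_1,Q_1)>\Mirr(M_0,Q_0).
\end{equation}
If (\ref{area}) holds, then for every $R$ there is a transition with $\Gamma\subset\{r\ge R\}$ and with $\sup_\M(|m|+|Q|)$ bounded independently of $R$.}

\medskip
The last statement says that the radiation can be prepared where the gravitational and electric fields are arbitrarily weak. The proof occupies Sections 3--6.

\head{Corollary 2.3 (Sharpness of the Christodoulou--Ruffini bound)}
{\it Let $0<|Q_0|<M_0$ and $E>0$. There is a transition starting from $(M_0,Q_0)$ with $E_{\rm out}-E_{\rm in}=E$ if and only if
\begin{equation*}
E<M_0-\Mirr(M_0,Q_0).
\end{equation*}
Its final state can be taken to be a Schwarzschild black hole.}

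\medskip
{\it Proof.} By (\ref{energies}), $E=M_0-M_1$. Necessity follows from Proposition 2.1 and $M_1\ge\Mirr(M_1,Q_1)$. For sufficiency, apply Theorem 2.2 with $(M_1,Q_1)=(M_0-E,0)$. $\Box$

\section{Slowly varying horizons}

In this section, we construct the data on $\Hor$ and reduce the field equations to a single transport equation. The three lemmas below are proven in the Appendix.

\subsection{Quasi-static processes}

Let $s=\eps v$ be the rescaled time, and let a dot denote $d/ds$. A {\it protocol} from $(M_0,Q_0)$ to $(M_1,Q_1)\neq(M_0,Q_0)$ consists of smooth real functions $a_*,\sigma_*,q,\rho_*$ of $s\ge0$. They represent the amplitude and the frequency of the field on the horizon, and the charge and the radius of the horizon. We make the following assumptions.
\begin{itemize}
\item[(B1)] The functions $a_*$ and $\sigma_*$ have compact support in $(0,1)$, and $|q|<\rho_*$. For $s=j\in\{0,1\}$, we have $q=Q_j$ and $\rho_*=r_+(M_j,Q_j)$.
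\item[(B2)] {\it Balance of charge and area.}
\begin{equation*}
\dot q=\sigma_*a_*^2,\qquad \tfrac12(1-q^2/\rho_*^2)\,\dot\rho_*=\sigma_*^2a_*^2 .
\end{equation*}
\item[(B3)] {\it Gap condition.} The frequency at infinity, $\omega_*:=\sigma_*+q/\rho_*$, does not vanish on $S:=\operatorname{supp}a_*$.
\end{itemize}
The instantaneous mass is $M_*:=\rho_*/2+q^2/2\rho_*$. By (B2), $\dot M_*=\omega_*\dot q=\omega_*\sigma_*a_*^2$. Hence $M_*$ decreases when $\omega_*$ lies between $0$ and $q/\rho_*$, which is the superradiant range.

\head{Lemma 3.1}
{\it If (\ref{area}) holds, then there is a protocol from $(M_0,Q_0)$ to $(M_1,Q_1)$.}

\medskip
We fix a protocol from now on. It can be corrected so that the constraints, as well as the initial and final conditions, hold exactly.

\head{Lemma 3.2 (Data on the horizon)}
{\it For small $\eps>0$ there are a number $\theta=1+O(\eps)$ and a smooth nondecreasing function $\rho=\rho_*+O(\eps)$ with the following properties. Put $a:=\theta^{-1/2}a_*$ and $\sigma:=\theta\sigma_*$. Then the values
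\begin{equation}\label{data}
r=\rho(s),\quad b=\eps\dot\rho(s),\quad\Omega=1,\quad Q=q(s),\quad\omega=\sigma(s),\quad r\phi=\sqrt\eps\,a(s)
\end{equation}
satisfy (\ref{con}), with $L=d/dv$. One has $m=M_0$ near $s=0$, and $(\rho,m)=(r_+(M_1,Q_1),M_1)$ for $s\ge1$. Each $s$-derivative of $\rho$ is bounded uniformly in $\eps$.}

\subsection{The reduced equation}

We use the coordinates $v$ and $x:=r-\rho(\eps v)\ge0$, and denote by $T$ the derivative in $v$ at fixed $x$. Then $L=T+\beta\,\partial_x$, where $\beta:=b-\eps\dot\rho$. We set
\begin{equation*}
r\phi=\sqrt\eps\,\psi,\quad \chi:=\psi',\quad\Pi:=\D\psi,\quad\xi:=\chi-\frac\psi r,\quad p:=\Omega\Big(m-\frac{Q^2}{2r}\Big).
\end{equation*}
Equations (\ref{Qm}) and (\ref{hyp}), with the values (\ref{data}) at $x=0$, are solved by
\begin{equation}\label{quad}
\begin{aligned}
\psi&=a+\int_0^x\chi, &\quad \log\Omega&=\eps\int_0^x\frac{|\xi|^2}{r},\\
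Q&=q+\eps\int_0^x\im(\overline\psi\chi), & \omega&=\sigma+\int_0^x\frac{\Omega Q}{r^2},\\
b&=\frac\Omega2-\frac pr, & p&=\frac\rho2-\eps\rho\dot\rho+\int_0^x\frac\Omega2\Big(\eps|\xi|^2+\frac{Q^2}{r^2}\Big),
\end{aligned}
\end{equation}
where the integrals are taken at fixed $v$. Note that $\beta=0$ at $x=0$, and that
\begin{equation}\label{bprime}
b'=\frac{p}{r^2}-\frac{\Omega Q^2}{2r^3}=\frac{\Omega}{r^2}\Big(m-\frac{Q^2}{r}\Big),\qquad m'=\frac{\eps b}{\Omega}|\xi|^2+\frac{QQ'}{r}.
\end{equation}
All quantities are thus determined by $\chi$, and (\ref{wave}) becomes a nonlocal transport equation of the type introduced by Christodoulou \cite{Ch2},
\begin{equation}\label{red}
T\chi+\beta\chi'+(b'-i\omega)\chi=W\psi .
\end{equation}
Since $(\D f)'=(\D+b')f'-i\omega'f$ for any $f$, it implies
\begin{equation}\label{Pi}
\Pi'=\overline W\psi,\qquad \Pi|_{x=0}=\eps\dot a-i\sigma a .
\end{equation}

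Fix $x_1>0$, and let $\Gamma=\{x=x_\Gamma(v)\}$ be the outgoing ray with $x_\Gamma(0)=x_1$. We write $\M_V:=\{0\le v\le V,\ 0\le x\le x_\Gamma(v)\}$. The function $\chi=0$ solves (\ref{red}) as long as $a$ vanishes. From now on, a {\it solution} means a smooth solution of (\ref{quad}), (\ref{red}) with $\chi=0$ near $v=0$.

\head{Lemma 3.3}
{\it (i) A solution on $\M_V$ with $|\chi|\le H$ and $x_\Gamma\le H$ at $v=V$ extends to $\M_{V+t}$, where $t>0$ depends only on $H$ and on the data (\ref{data}).

(ii) Every solution defines a solution of (\ref{EM}) which satisfies (A1).}

\section{Adiabatic estimates in the near zone}

In this section, we control the solution up to a distance from the horizon that is slightly smaller than $1/\eps$. Let $\gamma\in(0,1/10]$, and let $k\ge2/\gamma$ be an integer. Both will be fixed in Section 5. Put
\begin{equation*}
x_1:=\eps^{-1+2\gamma}-1,\qquad \ell:=1+x,\qquad\lambda:=\eps^{1-\gamma}\ell,\qquad\eta:=\eps^\gamma|\log\eps| .
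\end{equation*}
In the {\it near zone} $0\le x\le x_1$ we have
\begin{equation}\label{scales}
\eps\ell\le\eps^{2\gamma},\qquad\lambda\le\eps^\gamma,\qquad\ell\lambda^{k/2}\le1,\qquad\eps^j\le\eps^\gamma\lambda^j/\ell\quad(j\ge1).
\end{equation}

It is important to distinguish two kinds of constants. The letter $K$ denotes constants that depend {\it only on the protocol}. The letter $C$ denotes constants that may also depend on $\gamma$, $k$ and the constants $B_0$, $B$ in the continuity arguments below. All statements hold for $\eps$ small enough, depending on these parameters. Constants and $o(1)$ terms, which refer to $\eps\to0$, are uniform in $V$.

By (B3), we may fix $\delta>0$ such that $s\in(0,1)$ and $|\omega_*(s)|\ge3\delta$ whenever $\dist(s,S)\le3\delta$.

\head{Proposition 4.1}
{\it There is $k_0$, depending only on the protocol, such that, if $k\ge k_0$, every solution on $[0,V]\times[0,x_1]$ has the following properties.
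\begin{itemize}
\item[(i)] $|\psi|+|\chi|+|\Pi|\le Ke^{-s}$. If $\dist(s,S)\ge\delta$, then $K$ may be replaced by $\eps^2$.
\item[(ii)] $(\Omega,Q,m,\omega)=(1,q,M_*,\omega_*-q/r)+o(1)$, and $K^{-1}\le\ell^2b'\le K$.
\item[(iii)] $|T^j\chi|+|T^j\omega|+|T^j\beta|\le C\eps^{\gamma j}$, for $1\le j\le k$.
\end{itemize}}

{\it Proof.} We write $\psi_j=T^j\psi$, $\chi_j=T^j\chi$ and $\Pi_j=T^j\Pi$. By continuity in $V$, it suffices to assume
\begin{equation}\label{boot}
|\psi|+|\chi|\le B_0,\qquad|\chi_j|\le\lambda^j,\qquad|\psi_j|\le\lambda^j+\ell\lambda^k\qquad(1\le j\le k),
\end{equation}
and to derive (i)--(iii) together with a strict improvement of (\ref{boot}). By (\ref{scales}), these assumptions give $|\psi_j|\le C\ell\lambda^j$ for $0\le j\le k$, and $|\psi_j|\le C\lambda^j$ for $j\le k/2$.

\medskip
{\it Step 1. The coefficients.} Since $r$ is comparable to $\ell$ and $|T^nr|\le C\eps^n$ for $n\geq1$, we have $|T^j\xi|\le C\lambda^j$ for $0\le j\le k$. We claim that
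\begin{equation}\label{OQ}
|T^j\log\Omega|+|T^j(Q-q)|\le C\eps\ell\lambda^j\qquad(0\le j\le k).
\end{equation}
For $\Omega$, this is immediate from (\ref{quad}). For $Q$, we must bound $\int_0^x\overline\psi_n\chi_{j-n}$ by $C\ell\lambda^j$. If $n\le k/2$, the integrand is at most $C\lambda^j$. If $n>k/2$, then $j-n<k/2$, and the bound follows from
\begin{equation*}
\int_0^x\overline\psi_n\chi_{j-n}=\big[\overline\psi_n\psi_{j-n}\big]_0^x-\int_0^x\overline\chi_n\psi_{j-n}.
\end{equation*}

Inserting (\ref{OQ}) with $j=0$ in (\ref{quad}), we obtain the first part of (ii). The second part follows from (\ref{bprime}), because $M_*-q^2/\rho_*=(\rho_*^2-q^2)/2\rho_*$ is bounded away from zero. Put $\beta_0:=x/\ell$ and $c:=\beta_0/\beta$. Since $\beta=\int_0^xb'$, the function $c$ is smooth, and
\begin{equation}\label{zero}
K^{-1}\le c\le K,\qquad|\omega|\le K,\qquad|W|\le K\ell^{-2}.
\end{equation}
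Moreover, there is $x_0\ge1$, depending only on the protocol, such that
\begin{equation}\label{gap}
|\omega|\ge\delta\qquad\text{if }x\ge x_0\text{ and }\dist(s,S)\le3\delta.
\end{equation}

Now let $1\le j\le k$. By (\ref{scales}) and (\ref{OQ}), the derivatives $T^jr$, $T^j\Omega$ and $T^jQ$ are bounded by $C\eps^\gamma\lambda^j$. By (\ref{quad}), so is $T^jp$. Hence
\begin{equation}\label{high1}
|T^jb'|+|T^j\omega'|+|T^jW|\le C\eps^\gamma\lambda^j\ell^{-2}.
\end{equation}
We integrate this, using $\int_0^x\lambda^j\ell^{-2}\le\lambda^j\ell^{-1}\log\ell$ and $\log\ell\le C\beta_0|\log\eps|$. The result is
\begin{equation}\label{high2}
|T^j\omega|+|T^j\beta|+|T^jc|\le C\eta\lambda^j\ell^{-1}.
\end{equation}
In particular, (iii) holds.

\medskip
{\it Step 2. The differentiated equations.} Let
\begin{equation*}
{\mathcal L}:=\beta_0\partial_x+cT+c(b'-i\omega),\qquad\|f\|_x:=\sup_{[0,V]\times[0,x]}|f|.
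\end{equation*}
Traced backwards, each characteristic of ${\mathcal L}$ reaches $v=0$, with $x$ nonincreasing. We have $cb'>0$ everywhere, and $cb'\ge K^{-1}$ for $x\le1$. This is the red-shift effect; compare \cite{DR}. Since $\beta_0\ge1/2$ for $x\ge1$, integration along characteristics gives, for $f$ vanishing at $v=0$,
\begin{equation}\label{transport}
\begin{aligned}
\|f\|_x&\le K\|{\mathcal L}f\|_x&&(x\le1),\\
\|f\|_x&\le\|f\|_1+2\int_1^x\|{\mathcal L}f\|_y\,dy&&(x\ge1).
\end{aligned}
\end{equation}
Equation (\ref{red}) reads ${\mathcal L}\chi=cW\psi$. We apply $T^j$ to it, to (\ref{Pi}), and to the definition of $\Pi$. Since $T$ commutes with $\beta_0\partial_x$, we find
\begin{align}
{\mathcal L}\chi_j&=cW\psi_j+R_j^{(1)},\label{e1}\\
\Pi_j'&=\overline W\psi_j+R_j^{(2)},\label{e2}\\
i\omega\psi_j&=\psi_{j+1}+\beta\chi_j-\Pi_j+\ell R_j^{(3)}.\label{e3}
\end{align}
The remainders vanish for $j=0$. For $1\le j\le k$, (\ref{high1}) and (\ref{high2}) show that each of them satisfies
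\begin{equation}\label{rem}
|R_j|\le\frac{C\eta}{\ell}\sum_{n=1}^j\lambda^n\Big(\frac{|\psi_{j-n}|}{\ell}+|\chi_{j-n}|+|\chi_{j-n+1}|\Big)\le\frac{C\eta\lambda^j}{\ell}.
\end{equation}

\medskip
{\it Step 3. Times away from $S$.} Let $w_0(v):=\exp(-\eps^{-2\gamma}\dist(\eps v,S))$. This function is Lipschitz, with $|T\log w_0|\le\eps^{1-2\gamma}\le1/\ell$. Put $G(x):=\sum_{j\le k}\|\chi_j/w_0\|_x$. Since $w_0=1$ on the support of $a$,
\begin{equation*}
\sum_{j\le k}\|\psi_j/w_0\|_x\le C+\int_0^xG .
\end{equation*}
We apply (\ref{transport}) to $\chi_j/w_0$, using (\ref{e1}) and the first inequality in (\ref{rem}). For $x\le1$ this gives $G\le C+C\int_0^xG+o(1)G$, and for $x\ge1$ it gives $G\le C+C\int_1^xG/\ell$. Therefore $G\le C\ell^C$. Together with (\ref{Pi}), this yields
\begin{equation}\label{dead}
|\Pi|+\sum_{j\le k}(|\psi_j|+|\chi_j|)\le\eps^{-C}w_0\le\eps^{k+1}e^{-s}\qquad\text{if }\dist(s,S)\ge\delta.
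\end{equation}

\medskip
{\it Step 4. The highest derivative.} We denote by $d_0$ any bound of the form $K$, and by $d_j$, $j\ge1$, any bound of the form $C\eta\lambda^j$. The values of $\psi_j$ and $\Pi_j$ at $x=0$ are at most $d_j$, and so are the integrals of the bounds (\ref{rem}) over $[0,x]$. For $x\le x_0$, (\ref{transport}) and (\ref{e1}) give
\begin{equation*}
\|\chi_j\|_x\le d_j+K\|\psi_j\|_x\le d_j+K\int_0^x\|\chi_j\|_y\,dy.
\end{equation*}
By Gronwall's inequality,
\begin{equation}\label{compact}
\|\chi_j\|_x+\|\psi_j\|_x\le d_j\qquad(x\le x_0).
\end{equation}
Put $E_j(x):=\|\chi_j\|_x+\|\Pi_j\|_x$. It follows from (\ref{transport}), (\ref{e1}), (\ref{e2}) and (\ref{compact}) that, for all $x\le x_1$,
\begin{equation}\label{Ej}
E_j(x)\le d_j+K_1\int_0^x\frac{\|\psi_j\|_y}{(1+y)^2}\,dy .
\end{equation}
The constant $K_1$ comes from (\ref{zero}) and does not depend on $j$ or $k$. We choose $k_0:=2K_1$.

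For $j=k$, we insert $\|\psi_k\|_x\le d_k+\ell E_k$ in (\ref{Ej}). Since $K_1\int_0^x\lambda^k/\ell\le K_1\lambda^k/k\le\lambda^k/2$, we obtain $\sup E_k/\lambda^k\le C\eta+\frac12\sup E_k/\lambda^k$. Hence
\begin{equation}\label{induct}
E_j\le C\eta\lambda^j,\qquad\|\psi_j\|_x\le C\eta(\lambda^j+\ell\lambda^k)
\end{equation}
holds for $j=k$.

\medskip
{\it Step 5. The lower derivatives.} For $j<k$, we have
\begin{equation}\label{descent}
\|\psi_j\|_x\le d_j+K\|\psi_{j+1}\|_x+KE_j(x).
\end{equation}
Indeed, this follows from (\ref{e3}) at points where (\ref{gap}) applies, and from (\ref{dead}) or (\ref{compact}) at all other points. Let $j\geq1$, and suppose that (\ref{induct}) holds for $j+1$. Inserting (\ref{descent}) in (\ref{Ej}), we obtain
\begin{equation*}
E_j(x)\le d_j+K\int_0^x\frac{E_j(y)}{(1+y)^2}\,dy .
\end{equation*}
The kernel is now integrable, so that $E_j\le d_j$. With (\ref{descent}), this proves (\ref{induct}) for $j$, and hence for all $j\ge1$. In particular, $\|\psi_1\|_x\le1$. The same argument for $j=0$ then gives $E_0+\|\psi\|_x\le K$. We choose $B_0$ to be twice this constant. Since $\eta\to0$, all of (\ref{boot}) is improved. Finally, (i) follows from the last bound and (\ref{dead}). $\Box$

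\section{The wave zone}

In this section, we consider a solution on $\M_V$ and study it in the {\it wave zone} $x\ge x_1$. Our analysis is based on subtracting from $\psi$ an exactly outgoing wave. The remainder may grow like a large power of $r/x_1$, but only up to $r\sim1/\eps$, and this is harmless if $\gamma$ is small.

Let $\Sigma:=\{x=x_1\}$. By Proposition 4.1, $\beta=1/2+o(1)$ on $\Sigma$. Applying this up to a hypothetical first return of $\Gamma$ to $\Sigma$, we see that $x_\Gamma>x_1$ for $v>0$. Every outgoing ray in the wave zone therefore meets $\Sigma$ exactly once, and transversally. We label it by the value $u\ge0$ of $v$ at which this happens, and we put
\begin{equation*}
\nu:=-u',\qquad w:=e^{-\eps u}.
\end{equation*}
Differentiating $Lu=0$ gives $L\nu=-b'\nu$. On $\Sigma$ we have $\nu=1/\beta$ and $w=e^{-s}$. We also note that (\ref{quad}), (\ref{bprime}), Lemma 3.2 and Proposition 4.1(i) imply
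\begin{equation}\label{nearfinal}
|Q-Q_1|+|m-M_1|\le Ke^{-2s}\qquad(x\le x_1).
\end{equation}

\head{Proposition 5.1}
{\it One can choose $\gamma$ and $k$, depending only on the protocol, such that every solution on $\M_V$ satisfies, in the wave zone,
\begin{gather*}
|\chi|+|\Pi|\le Kw,\qquad|\psi|\le2\eps^{-1/4}w,\qquad|Q-Q_1|+|m-M_1|\le Kw^2,\\
(\Omega,b,\nu)=(1,\tfrac12,2)+o(1),\qquad|b'|+|W|\le Kr^{-2}.
\end{gather*}}

{\it Proof.} By continuity in $V$, it suffices to assume and to improve the bounds
\begin{equation}\label{boot2}
|Q|\le B,\qquad|\chi|\le Bw,\qquad|\psi|\le\eps^{-1/2}w,\qquad\nu\ge1,
\end{equation}
where $B\ge1$ is chosen below. They hold strictly on $\Sigma$ if $B$ is large.

\medskip
{\it Step 1. The coefficients.} Since $\nu\ge1$, integrals at fixed $v$ from $\Sigma$ to a point $(v,r)$ satisfy
\begin{equation}\label{wint}
\int w^n\,dr\le\min(r,1/\eps)\,w(v,r)^n\qquad(n=1,2).
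\end{equation}
We have $r\ge x_1\ge\frac12\eps^{-4/5}$, and hence $|\xi|\le Cw$. By (\ref{quad}) and (\ref{wint}), $\Omega=1+o(1)$ and $|p|\le C$. Consequently,
\begin{equation}\label{farcoef}
b=\tfrac12+o(1),\qquad|b'|+|\omega'|\le Cr^{-2},\qquad|W|\le Br^{-2}.
\end{equation}
The integrals of $|b'|$ and $|\omega'|$ along outgoing rays are thus $o(1)$. In particular, $\nu=2+o(1)$.

\medskip
{\it Step 2. The outgoing wave.} Let $\zeta(s)\in[0,1]$ be smooth, equal to $1$ if $\dist(s,S)\le\delta$, and equal to $0$ if $\dist(s,S)\ge2\delta$. On $\Sigma$, we invert $i\omega-T$ approximately by the iteration that is familiar from adiabatic theory (see, e.g., \cite{Ne}). Using (\ref{gap}), we define
\begin{equation*}
y_0:=\frac{\zeta\beta\chi}{i\omega},\qquad y_{j+1}:=\frac{Ty_j}{i\omega},\qquad y:=\sum_{j=0}^{k-1}y_j .
\end{equation*}
These functions are supported in $0<s<1$. By Proposition 4.1, $|y_0|\le K$ and $|y_j|\le C\eps^{\gamma j}$ for $1\le j\le k$. Moreover, $(i\omega-T)y=\zeta\beta\chi-i\omega y_k$.

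Let $Y$ solve $\D Y=0$ with $Y|_\Sigma=y$, and put $Z:=\psi-Y$. On $\Sigma$ we have $\beta Y'=(i\omega-T)y$. Since $\gamma k\ge2$ and $|(1-\zeta)\chi|\le\eps^2w$, it follows that
\begin{equation}\label{YZ0}
|Y|+|Y'|+|Z|\le Kw,\qquad|Z'|\le\eps w\qquad\text{on }\Sigma.
\end{equation}
Differentiating $\D Y=0$ and using (\ref{red}), we find
\begin{equation}\label{YZ}
(\D+b')Y'=i\omega'Y,\qquad(\D+b')Z'=WZ+\overline WY .
\end{equation}
The functions $|Y|$ and $w$ are constant along outgoing rays. Hence $|Y|+|Y'|\le Kw$ throughout the wave zone.

\medskip
{\it Step 3. The remainder.} Let $N(t)$ be the supremum of $(|Y|+|Z|)/w$ over the points of the wave zone with $r\le t$, or zero if there are none. Put $I(r):=\int_{x_1}^rN(t)t^{-2}dt$. Integrating (\ref{YZ}) along outgoing rays gives
\begin{equation}\label{Zprime}
|Z'|\le K(\eps+BI(r))\,w.
\end{equation}
We integrate this at fixed $v$, using (\ref{wint}) and (\ref{YZ0}), and obtain
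\begin{equation}\label{Nr}
N(r)\le K+K_2B\min(r,1/\eps)\,I(r).
\end{equation}
Since $dI/dr=N/r^2$, Gronwall's inequality implies
\begin{equation*}
I(r)\le\frac{K}{x_1}\exp\Big(K_2B\Big(1+\log\frac1{\eps x_1}\Big)\Big)\le C\eps^{1-2\gamma(1+K_2B)}.
\end{equation*}
Suppose that
\begin{equation}\label{gamma}
2\gamma(1+K_2B)\le1/5 .
\end{equation}
Then $I\le C\eps^{4/5}$, and (\ref{Zprime}) and (\ref{Nr}) give
\begin{equation}\label{Z}
|Z'|\le\eps^{3/4}w,\qquad|Z|\le\eps^{-1/4}w .
\end{equation}
Thus $|\chi|\le Kw$ and $|\psi|\le2\eps^{-1/4}w$.

\medskip
{\it Step 4. The charge.} The only large term in $\overline\psi\chi$ is $\overline ZY'$, and we remove it by writing
\begin{equation*}
\big(Q-\eps\im(\overline ZY)\big)'=\eps\im\big(\overline YY'+\overline YZ'+\overline ZZ'-\overline{Z'}Y\big).
\end{equation*}
By (\ref{Z}), the right side is at most $K\eps w^2$ in modulus, and $\eps|ZY|\le w^2$. Hence (\ref{nearfinal}) and (\ref{wint}) yield $|Q-Q_1|\le Kw^2$.

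We have shown that $|Q|+|\chi|/w\le K_3$, provided (\ref{gamma}) holds and $\eps$ is small. Neither $K_2$ nor $K_3$ depends on $B$, $\gamma$ or $k$. We now choose, in this order, $B:=2K_3+1$, then $\gamma$ satisfying (\ref{gamma}), and then $k\ge\max(k_0,2/\gamma)$. With these choices, (\ref{boot2}) is improved.

It remains to bound $m$ and $\Pi$. By (\ref{bprime}), $|m'|\le K\eps w^2$, and so $|m-M_1|\le Kw^2$. By (\ref{Pi}) and (\ref{farcoef}), $|\Pi|\le Kw+K\eps^{-1/4}w/x_1\le Kw$. $\Box$

\section{Quasi-static transitions}

We now combine the estimates of the last two sections.

\head{Theorem 6.1 (Adiabatic theorem for charged black holes)}
{\it Suppose assumptions (B1)--(B3) hold. Then there is $\gamma\in(0,1/10]$ such that, for all small $\eps>0$, there exists a transition from $(M_0,Q_0)$ to $(M_1,Q_1)$ with the following properties.
\begin{itemize}
\item[(i)] The black hole follows the protocol: $r_\Hor(v)=\rho_*(\eps v)+O(\eps)$, and
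\begin{equation*}
(m,Q,\Omega)=(M_*(\eps v),q(\eps v),1)+o(1),
\end{equation*}
uniformly for $v\ge0$ and $0\le r-r_\Hor(v)\le\eps^{-1+2\gamma}-1$.
\item[(ii)] On $\Gamma$, $r\ge\frac12\eps^{-4/5}$. On $\M$, $|m|+|Q|\le K$ and $|r\phi|\le2\eps^{1/4}$.
\item[(iii)] The energies (\ref{energies}) are the fluxes of the scalar radiation,
\begin{equation*}
E_{\rm in}=\int_\Gamma|\D(r\phi)|^2\,dv+o(1),\qquad E_{\rm out}=\frac14\int_0^\infty\lim_{v\to\infty}|(r\phi)'|^2\,dU .
\end{equation*}
\end{itemize}}

{\it Proof.} By Propositions 4.1 and 5.1, every solution on $\M_V$ satisfies $|\chi|\le K$ and $x_\Gamma\le x_1+V$. Repeated application of Lemma 3.3 therefore gives a smooth solution of (\ref{EM}) for all $v\ge0$, which satisfies (A1). Claims (i) and (ii) are contained in Lemma 3.2 and the two propositions.

We verify (A2). In the near zone, $b\ge\beta\ge K^{-1}x/\ell$, because $\dot\rho\ge0$. In the wave zone, $b=1/2+o(1)$. Hence every outgoing ray other than $\Hor=\{x=0\}$ crosses $\Sigma$, and afterwards satisfies $r\ge x_1+(v-u)/4$. We use $(u,v)$ as coordinates in the wave zone. Integrating (\ref{Pi}) from $\Sigma$, we obtain
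\begin{equation*}
|\Pi(u,v)|\le Ke^{-\eps v}+K\eps^{-1/4}\int_u^v\frac{e^{-\eps t}\,dt}{(x_1+v-t)^2},
\end{equation*}
and therefore
\begin{equation}\label{Piint}
\int_u^\infty|\Pi(u,v)|\,dv\le\frac K\eps+\frac{K\eps^{-5/4}}{x_1}\le\frac K\eps .
\end{equation}
The constraints (\ref{con}) read
\begin{equation}\label{con2}
LQ=-\eps\im(\overline\psi\Pi),\qquad Lm=\frac\eps\Omega\Big|\Pi-\frac{b\psi}r\Big|^2+\frac QrLQ .
\end{equation}
By (\ref{Piint}), both right sides are integrable along outgoing rays, so that $m$ and $Q$ converge. Since $L\log\nu$ and $\D\chi$ are $O(r^{-2})$ for fixed $\eps$, the functions $\nu$ and $|\chi|$ converge too, locally uniformly in $u$. By (\ref{Qm}), $\Omega/b\to2$. Hence $dU/du=2/\lim\nu=1+o(1)$, and $U$ has range $[0,\infty)$. This proves (A2). Property (A3) now follows from Lemma 3.2, (\ref{nearfinal}) and Proposition 5.1.

To prove the first formula in (iii), we integrate (\ref{con2}) along $\Gamma$. We have $\Omega=1+o(1)$ and $\eps\int|\Pi|^2dv\le K$, while
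\begin{equation*}
\eps\int_\Gamma\Big(\frac{|\psi\Pi|}{r}+\frac{|\psi|^2}{r^2}\Big)dv\le\frac{K\eps^{-1/4}}{x_1}=o(1).
\end{equation*}
For the second formula, we write $m|_\Gamma-m|_\Sigma=\int_0^vm'\,\nu^{-1}du$ at fixed $v$, and let $v\to\infty$. The left side tends to $M_\Gamma-M_1$. On the right side, $|m'|\le K\eps w^2$, and $m'\to\frac\eps2\lim|\chi|^2$ at fixed $u$, by (\ref{bprime}). The claim follows by dominated convergence. $\Box$

\bigskip
{\it Proof of Theorem 2.2.} Necessity is Proposition 2.1. The remaining claims follow from Lemma 3.1 and Theorem 6.1, with $\eps$ small. $\Box$

\bigskip
\noindent{\it Remarks.}
\begin{itemize}
\item[(1)] By Proposition 2.1, no nontrivial transition is exactly reversible. By Theorem 2.2, however, the charge can be moved to any other value of modulus less than $r_+(M_0,Q_0)$, with an arbitrarily small increase of the area. In this sense, the reversible transformations of \cite{CR} are limits of exact solutions.
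\item[(2)] For the transitions to Schwarzschild in Corollary 2.3, the efficiency used in \cite{ERP,BR} equals $E/(M_0-\Mirr(M_0,Q_0))$. It takes every value in $(0,1)$. The supremum of $E/M_0$ tends to $1/2$ as $|Q_0|/M_0\to1$.
\item[(3)] We have constructed the exterior region to the future of $\Gamma$, including the horizon. We make no claim about its continuation to spatial infinity, or about stability under perturbations of the incoming radiation. Extremal endpoints are excluded because (\ref{transport}) uses the red-shift. Rotating black holes require a different method, since the evolution in a spatial direction relies on spherical symmetry.
\end{itemize}

\section{Appendix}

\noindent{\bf Derivation of the equations in Section 2}

\smallskip
For the metric (\ref{metric}), one has $g^{vv}=0$, $g^{vr}=1/\Omega$ and $g^{rr}=2b/\Omega$, and the volume density is $\Omega r^2$. The wave equation becomes
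\begin{equation*}
D_v(r^2\phi')+\big(r^2D_v\phi+2br^2\phi'\big)'=0,
\end{equation*}
which is (\ref{wave}). Since $F^{rv}=-Q/\Omega r^2$, the $v$-component of the vector
\begin{equation*}
J^\nu:=\nabla_\mu F^{\mu\nu}+\im(\overline\phi D^\nu\phi)
\end{equation*}
vanishes if and only if the third equation in (\ref{hyp}) holds. In that case,
\begin{equation}\label{J}
\Omega r^2J^r=LQ+r^2\im(\overline\phi\,\D\phi).
\end{equation}
The angular part of the Ricci tensor is $(1-\Omega^{-1}(2rb)')g_{S^2}$. For a radial null vector $X$, one has $R_{\mu\nu}X^\mu X^\nu=-2r^{-1}\nabla^2r(X,X)$. The field $\Omega^{-1}\partial_r$ is geodesic, and $\nabla_LL=(b'+L\log\Omega)L$. This gives $R_{rr}=2r^{-1}(\log\Omega)'$, and hence the first two equations in (\ref{hyp}). Using these and (\ref{Qm}), one finds
\begin{equation}\label{RLL}
R_{\mu\nu}L^\mu L^\nu=-\frac2r\big(Lb-bb'-bL\log\Omega\big)=\frac{2\Omega}{r^2}\Big(Lm-\frac QrLQ\Big).
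\end{equation}
Thus (\ref{EM}) implies (\ref{hyp})--(\ref{con}).

Conversely, suppose that (\ref{hyp}) and (\ref{wave}) hold everywhere, and that (\ref{con}) holds on $\Hor$. The wave equation implies $\nabla_\nu J^\nu=0$, that is, $(\Omega r^2J^r)'=0$. By (\ref{J}), $J=0$. Let ${\mathcal E}$ be the difference between the Einstein tensor and its source. It is now divergence free. The first two equations in (\ref{hyp}) say that ${\mathcal E}_{rr}={\mathcal E}_{vr}=0$, so that ${\mathcal E}=\alpha_1dv^2+\alpha_2r^2g_{S^2}$. The divergence of this tensor is
\begin{equation*}
\frac{(r^2\alpha_1)'}{\Omega r^2}\,dv-\frac{2\alpha_2}{r}\,dr .
\end{equation*}
By (\ref{RLL}), $\alpha_1={\mathcal E}(L,L)$ vanishes on $\Hor$. Hence ${\mathcal E}=0$, and (\ref{EM}) holds. $\Box$

\head{Proof of Lemma 3.1, Section 3}

We work in the convex set $\{(q,\rho):|q|<\rho\}$, with $M=\rho/2+q^2/2\rho$. Call a vector {\it good} at a point if it is annihilated by neither of the forms
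\begin{equation*}
dq,\qquad dM=\frac q\rho\,dq+\frac12\Big(1-\frac{q^2}{\rho^2}\Big)d\rho .
\end{equation*}
Consider the segment joining the initial and the final state, with displacement $(z_1,z_2)$. By (\ref{area}), $z_2>0$. At a given point, the vector $(z_1+t,z_2)$ is good for all but at most two real $t$. Hence both vectors $(z_1\pm t,z_2)$ are good for some $t\in\{1,2,3\}$.

Divide the segment into $n$ equal parts. By compactness, if $n$ is large, each part can be replaced by two edges with displacements $(z_1\pm t,z_2)/2n$, which lie in $\{|q|<\rho\}$ and are good at all of their points.

Assign to the edges, in their order, disjoint closed intervals in $(0,1)$. On the interval belonging to an edge with displacement $(\Delta q,\Delta\rho)$, choose a real bump function $\varphi$ with $\int\varphi^2=1$, and put
\begin{equation*}
(\dot q,\dot\rho_*)=\varphi^2(\Delta q,\Delta\rho),\qquad\sigma_*=\frac12\Big(1-\frac{q^2}{\rho_*^2}\Big)\frac{\Delta\rho}{\Delta q},\qquad a_*=\varphi\sqrt{\frac{\Delta q}{\sigma_*}} .
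\end{equation*}
Outside these intervals, keep $(q,\rho_*)$ constant, put $a_*=0$, and extend $\sigma_*$ smoothly with compact support in $(0,1)$. Then (B1) and (B2) hold. On each edge, $\omega_*=dM/dq\ne0$, which is (B3). $\Box$

\head{Proof of Lemma 3.2, Section 3}

Put $h:=\rho\dot\rho$ and $\kappa(s,\rho):=(\rho^2-q(s)^2)/2\rho^3$. For the values (\ref{data}),
\begin{equation}\label{mH}
m=\frac\rho2+\frac{q^2}{2\rho}-\eps h .
\end{equation}
The first constraint is $\dot q=\sigma a^2$, which holds for every $\theta$. The second is
\begin{equation}\label{Ray}
\eps\dot h=\kappa h-f,\qquad f:=\sigma^2a^2+\eps^2\Big(\dot a-\frac{ah}{\rho^2}\Big)^2 .
\end{equation}
We solve this equation, together with $\dot\rho=h/\rho$, backwards from the constant solution $h=0$, $\rho=\rho_*(1)$ on $s\ge1$.

Let $\rho_\theta$ solve $\kappa\rho\dot\rho=\theta\sigma_*^2a_*^2$ with $\rho_\theta(1)=\rho_*(1)$. For $\theta$ near $1$, it exists on $[0,1]$ and is close to $\rho_*$. As long as $\rho$ remains in a small fixed neighborhood of $\rho_\theta$ and $|h|\le1/\eps$, we have $\kappa\ge K^{-1}$ and $0\le f\le K$. The formula
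\begin{equation}\label{Duh}
h(s)=\frac1\eps\int_s^1\exp\Big(-\frac1\eps\int_s^t\kappa\Big)f(t)\,dt
\end{equation}
then gives $0\le h\le K$. Differentiating (\ref{Ray}) $j$ times yields an equation of the same form for $h^{(j)}$. In it, $\kappa$ is replaced by $\kappa+O(\eps^2)$, and the source is bounded in terms of $h,\dots,h^{(j-1)}$. By induction, all derivatives of $h$ and $\rho$ are bounded uniformly in $\eps$. In particular, $\kappa\rho\dot\rho=\theta\sigma_*^2a_*^2+O(\eps)$, and Gronwall's inequality gives $\rho=\rho_\theta+O(\eps)$. The solution therefore exists on $[0,1]$, and these bounds are uniform for $\theta$ near $1$.

Since the endpoints of the protocol are distinct, $\sigma_*a_*$ is not identically zero. The variational equation then shows that $\partial_\theta\rho_\theta(0)<0$ at $\theta=1$. By (\ref{mH}), the value of $m$ at $s=0$ depends continuously on $\theta$ and equals
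\begin{equation*}
\frac{\rho_\theta(0)}2+\frac{Q_0^2}{2\rho_\theta(0)}+O(\eps).
\end{equation*}
At $\theta=1$, the leading term equals $M_0$ and has negative derivative. By the intermediate value theorem, $m=M_0$ at $s=0$ for some $\theta=1+O(\eps)$. By (\ref{con}), $m$ remains constant as long as $a$ vanishes. $\Box$

\head{Proof of Lemma 3.3, Section 3}

(i) Extend $\chi(V,\cdot)$ smoothly to $[0,H+2]$, with $|\chi|\le2H$. In (\ref{red}), multiply the coefficient $\beta$ by a smooth cutoff that equals $1$ on $[0,H+1]$ and vanishes near $H+2$. The characteristics then preserve the interval, and no boundary condition is needed. By (\ref{quad}) and (\ref{bprime}), the map
\begin{equation*}
\chi\mapsto(\beta,\ b'-i\omega,\ W\psi)
\end{equation*}
sends bounded sets of $C^n[0,H+2]$ to bounded sets of $C^{n+1}[0,H+2]$, for all $n\ge0$. It is Lipschitz in $C^0$ on bounded sets. Both statements are uniform in $v$.

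Define iterates by solving the linear transport equation whose coefficients and source are computed from the previous iterate. They are bounded in $C^0$ on an interval $[V,V+t]$, with $t$ as in the statement. The equation for their $n$-th derivative in $x$ is linear, with coefficients and source controlled by their $C^{n-1}$ norms. Hence they are bounded in every $C^n$ on the same interval. The Lipschitz property and Gronwall's inequality give convergence in $C^0$, and hence in every $C^n$.

The limit solves the equation. It is smooth in $v$ and joins the given solution smoothly, since the equation determines its $v$-derivatives. After decreasing $t$, we have $x_\Gamma\le H+1$, so that the cutoff has no effect on $\M_{V+t}$.

(ii) Equations (\ref{hyp}) and (\ref{wave}) hold by construction, and (\ref{con}) holds on $\Hor$ by Lemma 3.2. As shown above, this implies (\ref{EM}). Near $v=0$ we have $\psi=0$, so that $\Omega=1$ and $(m,Q)=(M_0,Q_0)$, by (\ref{quad}) and (\ref{bprime}). Finally, $\rho(0)>|Q_0|$, and $1-2M_0/r+Q_0^2/r^2=2\eps\dot\rho(0)\ge0$ at $r=\rho(0)$. These two facts imply $\rho(0)\ge r_+(M_0,Q_0)$. $\Box$

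\end{document}
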